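\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prps}[subsection]{Properties}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[subsection]{Definition}
\newtheorem{ejm}[subsection]{Example}

\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\rel}{\mathcal{R}}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\numberwithin{equation}{section}

\title[Mazur's conjecture and inert divisors]
{On Mazur's conjecture and the inert divisors of elliptic divisibility sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

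\begin{document}
\maketitle

\section*{Introduction}

Little is known about how the rational points of a variety $V$ over $\bq$ lie inside its real points. B.~Mazur~\cite{maz} proposed a series of conjectures on this subject. The strongest one was disproved by Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer~\cite{css}. We are concerned with a much weaker one, which we call \emph{Mazur's conjecture}: the closure of $V(\bq)$ in $V(\br)$ always has finitely many connected components.

This statement has strong consequences in logic. It implies that $\bz$ is not a Diophantine subset of $\bq$, and Cornelissen and Zahidi~\cite{cz0} showed that it even forbids a Diophantine model of the ring $\bz$ over $\bq$. Such a model would give much more than the undecidability of Hilbert's tenth problem over $\bq$. Poonen~\cite{po3} constructed models over some very large subrings of $\bq$, but his argument needs infinitely many primes to remain non-invertible.

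Over $\bq$ itself, the natural candidate for a model is the group of points of an elliptic curve of rank one, as proposed by Pheidas~\cite{ph0}. Addition is then Diophantine, and the difficulty is multiplication. The closest result known to us is due to Cornelissen and Zahidi~\cite{cz7}. They conjectured that the terms of certain elliptic divisibility sequences have primitive prime divisors of odd multiplicity which are inert in one of a fixed list of quadratic fields. From this they obtained a Diophantine definition of divisibility, and a definition of multiplication with one universal quantifier. Addition and divisibility alone cannot remove this quantifier, because their existential theory is decidable, see Lipshitz~\cite{lip}.

In this paper we obtain a Diophantine model, with no universal quantifier, from a hypothesis of the same kind. We use a curve whose points of order $2$ generate a cyclic cubic field $F$. Modulo a prime which is inert in $F$, the curve has an odd number of points, so these primes cannot tell a point from its double. The relation that they detect is therefore divisibility in $\bz[\frac12]$, and Denef~\cite{den} discovered that this relation does define multiplication existentially.

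The main result, Theorem~\ref{thm-main}, gives for instance the following statement. Let $P=(0,1)$ on the curve $y^2=x^3+x^2-4x+1$, and let $W_m^2$ be the denominator of $x(mP)$. \emph{Suppose that, for every large odd $m$, the integer $W_m$ has a primitive prime divisor $p\not\equiv\pm1,\pm5\pmod{13}$ whose exponent is prime to $3$. Then $\bz$ has a Diophantine model over $\bq$, and Mazur's conjecture is false.} A weaker hypothesis, called (H) below, is enough, and it is needed for only one curve.

We do not prove (H), so this falls short of a disproof of Mazur's conjecture. What we prove is that the two statements are incompatible; Remark~\ref{rem-heur} gives the heuristic reason to expect (H). The construction also has an unconditional consequence, Theorem~\ref{thm-sparse}: there is an infinite Diophantine subset of $\bq$ with only $o(\sqrt{\log B})$ elements of height at most $B$. Such a set is sparser than the set of rational points of any elliptic curve of positive rank.

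In~\S\ref{sec-dio} we recall Diophantine sets and the integrality conditions which cyclic algebras can express. In~\S\ref{sec-div} we define multiplication from divisibility in $\bz[\frac12]$. The curves and hypothesis (H) are introduced in~\S\ref{sec-adm}, and the main result is stated and proved in~\S\ref{sec-model}. The unconditional cases of the hypothesis and the sparse set are the subject of~\S\ref{sec-further}.

\section{Diophantine sets and cyclic algebras}\label{sec-dio}

\begin{dfn}
A subset of $\bq^k$ is \emph{Diophantine} if it is the projection of the set of rational solutions of a system of polynomial equations over $\bq$. A \emph{Diophantine model} of $\bz$ over $\bq$ is an injection $\bz\to\bq^k$ which carries $\bz$, the graph of addition and the graph of multiplication to Diophantine sets.
\end{dfn}

Diophantine sets are closed under finite unions, finite intersections, products and projections. The condition $x\neq0$ is Diophantine, and so is the image of the rational points of a variety under a morphism to affine space.

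Fix a cyclic cubic field $F$ and a generator $\sigma$ of its Galois group. For $u\in\bq^*$ consider the cyclic algebra
\[
A_u:=F\oplus Fj\oplus Fj^2,\qquad j^3=u,\qquad j\alpha=\sigma(\alpha)j\quad(\alpha\in F).
\]
It is central simple of degree $3$. Let $\Delta(u)$ be the finite set of primes $p$ for which $A_u\otimes\bq_p$ is a division algebra. At all other places, including the real one, $A_u$ splits. We use the following standard facts, see~\cite[Chapters 15, 17, 18]{pie}.
\begin{enumerate}
\item[(A1)] If $u$ is a cube in $\bq_p$, then $p\notin\Delta(u)$.
\item[(A2)] If $p$ is unramified in $F$, then $p\in\Delta(u)$ if and only if $p$ is inert in $F$ and $3\nmid v_p(u)$.
\item[(A3)] In a central division algebra over $\bq_p$, an element of reduced norm $1$ is integral over $\bz_p$.
\item[(A4)] If $\Delta(u)=\emptyset$, then $A_u\cong M_3(\bq)$. A cubic field $K$ embeds in $A_u$ whenever $K\otimes\bq_p$ is a field for all $p\in\Delta(u)$.
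\end{enumerate}

Put
\[
T(u):=\{\Trd(\xi)\mid \xi\in A_u,\ \Nrd(\xi)=1\}\subset\bq.
\]
These sets of traces were introduced for quaternion algebras by Poonen~\cite{po9} and developed by Koenigsmann~\cite{koe}. The next result is a special case of a result of Dittmann~\cite{dit}; in degree $3$ the proof is short.

\begin{prop}\label{prop-trace}
The set $\{(u,w)\mid u\in\bq^*,\ w\in T(u)\}$ is Diophantine, and
\[
T(u)=\{w\in\bq\mid v_p(w)\geq0\text{ for all }p\in\Delta(u)\}.
\]
\end{prop}

\begin{proof}
Once a basis of $F$ is fixed, $\Trd(\xi)$ and $\Nrd(\xi)$ are polynomials over $\bq$ in $u$ and the nine coordinates of $\xi$. This gives the first assertion. The inclusion $\subset$ follows from (A3).

Conversely, let $w$ be integral at the primes of $\Delta(u)$. If $\Delta(u)=\emptyset$, take for $\xi$ the companion matrix of $X^3-wX^2-1$. Otherwise consider
\[
g(X):=X^3-wX^2+bX-1,\qquad b\in\bz.
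\]
Let $p\in\Delta(u)$. Zero is not a root of $g$ modulo $p$, and each element of $\bbf_p^*$ is a root for exactly one class of $b$ modulo $p$. Hence some class of $b$ makes $g$ irreducible modulo $p$. By the Chinese remainder theorem, one $b$ does this for all $p\in\Delta(u)$. Then $\bq[X]/(g)$ embeds in $A_u$ by (A4). The image of $X$ has reduced characteristic polynomial $g$, so it has reduced norm $1$ and reduced trace $w$.
\end{proof}

\section{Divisibility up to powers of two}\label{sec-div}

For a non-zero integer $a$, let $\odd(a)$ be its largest odd positive divisor.

\begin{dfn}
For $a,b\in\bz$ we write $a\preceq b$ if $a\neq0$ and $\odd(a)$ divides $b$. We write $a\approx b$ if either $a=b=0$, or both $a\preceq b$ and $b\preceq a$.
\end{dfn}

Thus $t\preceq1$ means that $t=\pm2^k$ with $k\geq0$. For non-zero $a,b$, the relation $a\approx b$ means that $b/a\in\pm2^{\bz}$. For odd $a$, the relation $a\preceq b$ is ordinary divisibility.

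The content of this section goes back to Denef~\cite{den}; see also Pheidas~\cite{ph87}. We prove it in the form that we need. The first step is multiplication by a power of two.

\begin{lem}\label{lem-shift}
Let $t,x,y\in\bz$ with $t\preceq1$. Then $y=tx$ if and only if
\[
x+j\approx y+jt\qquad\text{for }j=0,1,\dots,21.
\]
\end{lem}

\begin{proof}
If $y=tx$, then $y+jt=t(x+j)$ and the relations hold. Conversely, assume that they hold and that $\delta:=y-tx\neq0$.

At most nine of the $22$ values of $j$ satisfy $|x+j|\leq4$. Hence there are seven consecutive values for which the numbers $x+j$ have the same sign and absolute value at least $5$. For these values $y+jt$ is non-zero and monotone in $j$, so it has constant sign on four consecutive ones. For these four, the quotients
\[
\frac{y+jt}{x+j}=t+\frac{\delta}{x+j}
\]
have the same sign, are strictly monotone in $j$, and belong to $\pm2^{\bz}$. Let $\rho_1>\rho_2>\rho_3>\rho_4>0$ be their absolute values. Each is at least twice the next, so
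\[
\rho_1-\rho_2\geq\rho_2\geq2\rho_3>2(\rho_3-\rho_4).
\]
The four values of $|x+j|$ are $n,n+1,n+2,n+3$ for some $n\geq5$. Therefore $\rho_1-\rho_2$ and $\rho_3-\rho_4$ are, in some order,
\[
\frac{|\delta|}{n(n+1)}\qquad\text{and}\qquad\frac{|\delta|}{(n+2)(n+3)}.
\]
The ratio of the larger to the smaller is at most $56/30<2$, a contradiction.
\end{proof}

\begin{lem}\label{lem-square}
Let $x,y\in\bz$. Then $y=x^2$ if and only if there are integers $t,s,z,w$ such that:
\begin{enumerate}
\item[(S1)] $t$ is even, $t\preceq1$ and $s\preceq1$;
\item[(S2)] $2x+1\preceq t-1$, \ $2x-1\preceq t-1$ \ and \ $4y+1\preceq t-1$;
\item[(S3)] $tz-z=s-1$ \ and \ $tw-w=sz-z$;
\item[(S4)] $t-1\preceq z-x$ \ and \ $t-1\preceq w-y$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume these conditions and put $d:=t-1$, which is odd. By (S3) we have $dw=(s-1)z=dz^2$, so $w=z^2$. By (S4), $d$ divides $y-x^2$. Since $2x+1$ and $2x-1$ are odd and coprime, (S2) gives
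\[
|d|\geq|4x^2-1|\geq3x^2,\qquad |d|\geq|4y+1|\geq3|y|.
\]
Hence $|y-x^2|<|d|$, and $y=x^2$.

Conversely, let $y=x^2$. Choose $t=2^k$, with $k\geq1$, congruent to $1$ modulo the odd integer $(4x^2-1)(4y+1)$. Choose $n\geq1$ with $n\equiv x\pmod{t-1}$, and put
\[
s:=t^n,\qquad z:=1+t+\dots+t^{n-1},\qquad w:=z^2.
\]
Then $z\equiv n\equiv x\pmod{t-1}$, and (S1)--(S4) hold.
\end{proof}

\begin{prop}\label{prop-mult}
The graph of multiplication is positive existentially definable in $(\bz;0,1,+,\preceq)$.
\end{prop}

\begin{proof}
The only products of variables in Lemma~\ref{lem-square} are $tz$, $tw$ and $sz$, and Lemma~\ref{lem-shift} defines them. So squaring is definable, and $2xy=(x+y)^2-x^2-y^2$.
\end{proof}

\section{Admissible curves}\label{sec-adm}

\begin{dfn}
An \emph{admissible pair} $(E,P)$ consists of an elliptic curve $E:y^2=f(x)$ and a point $P\in E(\bq)$ of infinite order, such that $E(\bq)$ has rank one and $f\in\bz[x]$ is a monic irreducible cubic whose splitting field $F$ is cyclic of degree $3$.
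\end{dfn}

Fix such a pair, and let $S$ be the set of primes dividing $2\operatorname{disc}(f)$. From now on, an \emph{inert prime} is a prime $p\notin S$ which is inert in $F$; equivalently, $f$ is irreducible modulo $p$. For $n\neq0$ write, in lowest terms,
\[
x(nP)=\frac{U_n}{W_n^2},\qquad y(nP)=\frac{V_n}{W_n^3},\qquad W_n>0.
\]
For $p\notin S$, let $r_p$ be the order of $P$ in $E(\bbf_p)$. Since $p$ is odd, the theory of the formal group~\cite[IV.6.4, VII.2.2]{sil} gives
\begin{equation}\label{eq-formal}
p\mid W_n\iff r_p\mid n,\qquad\quad
v_p(W_{kn})=v_p(W_n)+v_p(k)\ \text{ if }p\mid W_n.
\end{equation}
We call $p$ a \emph{primitive divisor} of $W_m$ if $r_p=m$.

\begin{prps}\label{prps-inert}
Let $p$ be an inert prime and let $a,b$ be non-zero integers. Then:
\begin{enumerate}
\item[(I1)] $v_p(W_a)=v_p(W_{\odd(a)})$.
\item[(I2)] If $a\preceq b$, then $v_p(W_a)\leq v_p(W_b)$.
\item[(I3)] $v_p(y(aP))=-3v_p(W_a)$.
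\end{enumerate}
\end{prps}

\begin{proof}
As $f$ has no root in $\bbf_p$, the group $E(\bbf_p)$ has odd order. So $r_p$ is odd, and it divides $a$ if and only if it divides $\odd(a)$. Now (I1) follows from~\eqref{eq-formal}, and (I2) follows from (I1) and~\eqref{eq-formal}. Property (I3) is clear if $p\mid W_a$. Otherwise $x(aP)$ is integral at $p$, and $y(aP)^2=f(x(aP))$ is a unit at $p$.
\end{proof}

\begin{dfn}\label{dfn-H}
Let $\cm=\cm(E,P)$ be the set of odd $m\geq1$ such that $W_m$ has an inert primitive divisor $p$ with $3\nmid v_p(W_m)$. We say that $(E,P)$ \emph{satisfies} (H) if there is a finite set $C$ of odd positive integers with the following property: for every odd $m\geq1$ there is $c\in C$ such that $cm\in\cm$.
\end{dfn}

If $\cm$ contains all large odd integers, then (H) holds, with $C$ consisting of one large odd number.

\begin{ejm}\label{ejm-13}
Let $f=x^3+x^2-4x+1$, of discriminant $13^2$, and let $P=(0,1)$. Here $F$ is the cubic field of conductor $13$, which has class number one. The polynomial $f$ belongs to the family $x^3+kx^2-(k+3)x+1$ with $k^2+3k+9$ squarefree. For this family, Washington~\cite{was} proved that the rank of $E(\bq)$ is at most one more than the $2$-rank of the class group of $F$. Since $x(3P)=-20/9$ is not an integer, $P$ has infinite order. So the pair is admissible.

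The inert primes are the primes $p\neq2,13$ with $p\not\equiv\pm1,\pm5\pmod{13}$. The odd parts of $W_1,\dots,W_8$ are
\[
1,\quad 1,\quad 3,\quad 5,\quad 47,\quad 3\cdot53,\quad 7\cdot467,\quad 5\cdot389.
\]
The primitive divisors $5$, $53$ and $389$ of the terms of even index split in $F$, as (I1) requires. We have $3,7\in\cm$ and $1,5\notin\cm$.
\end{ejm}

\begin{rem}\label{rem-heur}
The following argument, which follows the pattern of the one in~\cite{cz7}, is only heuristic and is not used in any proof. The part of $W_m$ made of primitive divisors has logarithm of order $m^2$, see~\cite{sil88}. Among the integers up to $X$, those in which every inert prime has exponent divisible by $3$ form a proportion of order $(\log X)^{-2/3}$, see~\cite{ser}. One therefore expects an odd $m$ to lie outside $\cm$ with probability $m^{-4/3+o(1)}$, unless there is an algebraic obstruction, such as $F$ being contained in the field of definition of every point of order $m$. These probabilities have a finite sum, which suggests that $\cm$ contains all large odd integers. Hypothesis (H) asks for less than this.
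\end{rem}

\section{A model of the integers}\label{sec-model}

Let $(E,P)$ be admissible. Since $f$ has no rational root, $E(\bq)$ is contained in the affine curve obtained by removing the points of order $2$. This curve is embedded in the plane by $\iota:=(x/y,1/y)$, with $\iota(O)=(0,0)$. We call a subset of $\bz^k$ \emph{$P$-Diophantine} if its image under
\[
(n_1,\dots,n_k)\mapsto(\iota(n_1P),\dots,\iota(n_kP))
\]
is a Diophantine subset of $\bq^{2k}$.

If $e$ is the index of $\bz P$ in $E(\bq)$, then $\bz P$ is the union of the sets $iP+eE(\bq)$ for $0\leq i<e$. Hence $\bz$ is $P$-Diophantine. So are $\bz\setminus\{0\}$, all singletons and, by the group law, the graph of addition. Every set which is positive existentially definable from $P$-Diophantine relations is again $P$-Diophantine.

Choose an integer $x_0$ smaller than the roots of $f$, so that $x(nP)\neq x_0$ for all $n\neq0$. The groups $\bq_q^*/\bq_q^{*3}$ are finite. We can therefore choose a finite set $\Gamma$ of non-zero integers such that, for each $u\in\bq^*$, some $\gamma\in\Gamma$ makes $\gamma u$ a cube in $\bq_q$ for all $q\in S$. Call a prime \emph{exceptional} if it divides an element of $\Gamma$. For non-zero integers $a,b$ define
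\[
\rel(a,b)\quad:\Longleftrightarrow\quad
\frac{y(aP)}{y(bP)}\in T\bigl(\gamma\,(x(aP)-x_0)\bigr)\ \text{ for some }\gamma\in\Gamma.
\]

\begin{prop}\label{prop-rel}
The relation $\rel$ is $P$-Diophantine. For non-zero integers $a,b$:
\begin{enumerate}
\item[(R1)] If $a\preceq b$, then $\rel(a,b)$ holds.
\item[(R2)] If $\rel(a,b)$ holds and $p$ is a non-exceptional inert prime with $3\nmid v_p(W_a)$, then $r_p$ divides $b$.
\end{enumerate}
\end{prop}

\begin{proof}
The first assertion follows from Proposition~\ref{prop-trace}. Put $w:=y(aP)/y(bP)$. By (I3),
\begin{equation}\label{eq-val}
v_p(w)=3\bigl(v_p(W_b)-v_p(W_a)\bigr)\qquad\text{for every inert prime }p.
\end{equation}

Assume that $a\preceq b$. Choose $\gamma\in\Gamma$ such that $u:=\gamma(x(aP)-x_0)$ is a cube at all primes of $S$. By (A1) and (A2), the set $\Delta(u)$ consists of inert primes. By~\eqref{eq-val} and (I2), $w$ is integral at all of them. Hence $w\in T(u)$ by Proposition~\ref{prop-trace}, which proves (R1).

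For (R2), let $u=\gamma(x(aP)-x_0)$, with $\gamma\in\Gamma$, satisfy $w\in T(u)$. We have $v_p(W_a)>0$ and $p\nmid\gamma$, so $v_p(u)=-2v_p(W_a)$ is prime to $3$. Then $p\in\Delta(u)$ by (A2), and hence $v_p(w)\geq0$. By~\eqref{eq-val}, $p$ divides $W_b$, that is, $r_p\mid b$.
\end{proof}

We can now state the main result.

\begin{thm}\label{thm-main}
Let $(E,P)$ be an admissible pair which satisfies {\rm(H)}. Then $n\mapsto\iota(nP)$ is a Diophantine model of $\bz$ over $\bq$. Moreover, a subset of $\bz^k$ is $P$-Diophantine if and only if it is computably enumerable.
\end{thm}

\begin{cor}\label{cor-mazur}
If some admissible pair satisfies {\rm(H)}, then there is a smooth irreducible affine variety $V$ over $\bq$ such that the closure of $V(\bq)$ in $V(\br)$ has infinitely many connected components.
\end{cor}

\begin{cor}\label{cor-runs}
Mazur's conjecture implies that, for every admissible pair and every $k\geq0$, there are infinitely many odd $m$ such that none of $m,3m,5m,\dots,(2k+1)m$ belongs to $\cm$.
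\end{cor}

\begin{proof}[Proof of Theorem~{\rm\ref{thm-main}}]
Let $C$ be as in Definition~\ref{dfn-H}. Let $N$ be an odd positive integer larger than $r_p$ for each of the finitely many exceptional inert primes $p$. We claim that, for non-zero $a,b$,
\begin{equation}\label{eq-def}
a\preceq b\quad\Longleftrightarrow\quad\rel(cNa,cNb)\ \text{ for all }c\in C.
\end{equation}
If $a\preceq b$, then $cNa\preceq cNb$, and (R1) applies.

Conversely, assume the right-hand side and put $m:=\odd(a)$. By (H), applied to $Nm$, there are $c\in C$ and an inert prime $p$ such that
\[
r_p=cNm,\qquad 3\nmid v_p(W_{cNm}).
\]
Since $r_p\geq N$, the prime $p$ is not exceptional. By (I1), $v_p(W_{cNa})=v_p(W_{cNm})$. So (R2) shows that $cNm$ divides $cNb$, that is, $m\mid b$. This proves~\eqref{eq-def}.

Since $a\preceq0$ just means $a\neq0$, it follows that $\preceq$ is $P$-Diophantine. By Proposition~\ref{prop-mult}, so is the graph of multiplication, and we have a Diophantine model.

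By the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{mat}, every computably enumerable subset of $\bz^k$ is positive existentially definable in the ring $\bz$. Hence it is $P$-Diophantine. The converse follows by searching for rational solutions.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{cor-mazur}}]
We argue as in~\cite{cz0}. The group $E(\br)$ is compact, so the non-zero multiples of $P$ accumulate at $O$, and the numbers $x(nP)$ are unbounded above. Put $n_1:=1$, and let $n_{i+1}$ be the least $n>n_i$ with $x(nP)>x(n_iP)+1$. The set of the $n_i$ is computable. By Theorem~\ref{thm-main},
\[
D:=\{x(n_iP)\mid i\geq1\}
\]
is Diophantine. It is an infinite, closed and discrete subset of $\br$.

Write $D=\pi(Z(\bq))$, where $Z$ is an affine algebraic set and $\pi$ is a coordinate. Decompose $Z$ into finitely many smooth irreducible affine locally closed subvarieties. One of them, $V$, has $\pi(V(\bq))$ infinite. The function $\pi$ maps the closure of $V(\bq)$ into $D$, so it is constant on each connected component of this closure. There are therefore infinitely many components.
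\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{cor-runs}}]
Suppose that, for some pair and some $k$, all such $m$ are smaller than an odd integer $N$. Then (H) holds with $C=\{N,3N,\dots,(2k+1)N\}$, and Corollary~\ref{cor-mazur} contradicts Mazur's conjecture.
\end{proof}

\section{Further properties of admissible curves}\label{sec-further}

Nothing in this section depends on (H). We first use the cubic character of $F$ to find many elements of $\cm$. Congruence arguments of this kind appear in~\cite{cz7}, and they are combined with a sieve in~\cite{blrn} to obtain upper bounds for sets of points on elliptic curves.

Call an admissible pair \emph{normalized} if $W_1$ is divisible by the conductor of $F$ and by every prime of $S$. Every admissible pair becomes normalized when $P$ is replaced by a suitable multiple. Indeed, the non-zero multiples of $P$ accumulate at the origin of the compact group $\prod_{q\in S}E(\bq_q)$.

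\begin{prop}\label{prop-primes}
If $(E,P)$ is normalized, then every inert prime $\ell>3$ which does not divide $W_1$ belongs to $\cm$.
\end{prop}

\begin{proof}
We use the division polynomials, see~\cite[Exercise~3.7]{sil}. The polynomial $\psi_\ell\in\bz[x]$ has degree $d:=(\ell^2-1)/2$ and leading coefficient $\ell$. Hence the integer
\[
\Psi:=W_1^{2d}\,\psi_\ell(U_1/W_1^2)
\]
is congruent to $\ell U_1^d$ modulo $W_1$. In particular it is prime to $W_1$.

Let $\chi$ be a cubic Dirichlet character attached to $F$. Its conductor divides $W_1$, we have $\chi(-1)=1$, and $3\mid d$. Therefore $\chi(|\Psi|)=\chi(\ell)\neq1$. So some prime $p\mid\Psi$ satisfies $\chi(p)\neq1$ and $3\nmid v_p(\Psi)$. Since $p\nmid W_1$, this prime is outside $S$, it is inert, and $r_p\neq1$.

Finally, $x(\ell P)=\phi_\ell(x(P))/\psi_\ell(x(P))^2$, and the polynomials $\phi_\ell,\psi_\ell\in\bz[x]$ have no common root modulo the prime of good reduction $p$. Thus $v_p(W_\ell)=v_p(\Psi)>0$, and $r_p=\ell$.
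\end{proof}

\begin{rem}
The proposition covers two thirds of the primes. For a prime $\ell$ which splits in $F$, the same computation gives $\chi(|\Psi|)=1$, and nothing follows. A proof of (H) would need a different way of finding inert divisors.
\end{rem}

\begin{thm}\label{thm-sparse}
Let $(E,P)$ be a normalized admissible pair. The set
\[
\Sigma:=\{n\neq0\mid\rel(n,1)\}
\]
is $P$-Diophantine, contains every power of $2$, and has density zero in $\bz$. Consequently, there is an infinite Diophantine subset of $\bq$ with $o(\sqrt{\log B})$ elements of height at most $B$.
\end{thm}

\begin{proof}
The first two assertions follow from Proposition~\ref{prop-rel}. For each prime $\ell$ as in Proposition~\ref{prop-primes}, choose an inert prime $p_\ell$ with $r_{p_\ell}=\ell$ and $3\nmid v_{p_\ell}(W_\ell)$. Then $\ell\leq\#E(\bbf_{p_\ell})\leq3p_\ell$. In particular, for $L$ large, $p_\ell$ is not exceptional whenever $\ell>L$.

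Let $\ell>L$ be such a prime, and let $n\in\Sigma$ be divisible by $\ell$. If $p_\ell\nmid n/\ell$, then $v_{p_\ell}(W_n)=v_{p_\ell}(W_\ell)$ by~\eqref{eq-formal}, and (R2) gives $\ell\mid1$, which is absurd. So $\ell p_\ell$ divides $n$. For every finite set $\Lambda$ of such primes, the upper density of $\Sigma$ is therefore at most
\[
\prod_{\ell\in\Lambda}\Bigl(1-\frac1\ell\Bigr)+\sum_{\ell\in\Lambda}\frac1{\ell p_\ell}
\leq\prod_{\ell\in\Lambda}\Bigl(1-\frac1\ell\Bigr)+\frac3L.
\]
By Dirichlet's theorem, the sum of the reciprocals of the inert primes diverges, so the product can be made arbitrarily small. Letting $L$ tend to infinity, we find that the density is zero.

Normalized pairs exist by Example~\ref{ejm-13}. The logarithmic height of $x(nP)$ is $\kappa n^2+O(1)$ for some $\kappa>0$, see~\cite[VIII.9]{sil}. Hence $\{x(nP)\mid n\in\Sigma\}$ has the required properties.
\end{proof}

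\end{document}
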